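\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Divisorial contractions to smooth points]{Divisorial contractions to smooth points are weighted blow-ups up to bounded degree}
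\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kawakita showed that a threefold divisorial contraction to a smooth point is a weighted blow-up. We prove that in any dimension $n$, the valuation of such a contraction becomes that of a weighted blow-up under a finite map of degree at most $2^{n4^n}$. In particular, the exceptional divisor has bounded degree of irrationality. Conversely, all varieties of given dimension and bounded irrationality occur, up to stable birational equivalence, as exceptional divisors in bounded dimension. A doubly exponential bound is unavoidable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The minimal model program simplifies a complex projective variety by two birational operations, flips and divisorial contractions. The Sarkisov program also uses the second operation backwards, since a link may begin by extracting a divisor from a given variety $X$. One therefore wants to know all divisorial contractions $f\colon Y\to X$ with a prescribed target.

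The basic case is that of an exceptional divisor $E$ contracted to a smooth point. For surfaces, $f$ is the ordinary blow-up. For threefolds the answer is the following.

\begin{theorem}[Kawakita \cite{Kaw}]\label{th:kaw}
A three-dimensional divisorial contraction to a smooth point is a weighted blow-up. In other words, $\ord_E$ is monomial in suitable local coordinates.
\end{theorem}

In higher dimension there are classification results under extra hypotheses on $Y$ or on the extremal ray, for instance \cite{Ando,AT}. Sankaran and Santos \cite{SS} studied which weighted blow-ups are terminal. With the equivariant Sarkisov program in view, Boissi\`ere and Floris \cite{BF} extended Theorem~\ref{th:kaw} to contractions that are equivariant under a connected group $G$ and whose centre is a $G$-simply connected orbit of codimension three. Their proof cuts down to a threefold, so it does not reach centres of larger codimension.

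We prove a form of Kawakita's theorem in every dimension, with no group action and no extra hypothesis.

\begin{theorem}\label{th:main}
Let $f\colon Y\to X$ be an $n$-dimensional divisorial contraction which contracts its exceptional divisor $E$ to a smooth point $P$. There are local coordinates $x_1,\dots,x_n$ at $P$ and polynomials $\varphi_j\in\C[x_1,\dots,x_j]$, monic of degree $d_j\geq1$ in $x_j$ and with $\varphi_j(0,\dots,0,x_j)=x_j^{d_j}$, such that:
\begin{enumerate}
\item $\ord_E$ is monomial in $\varphi_1,\dots,\varphi_n$;
\item $d_1\cdots d_n\leq 2^{n4^n}$.
\end{enumerate}
Thus, under the finite germ $\varphi\colon(X,P)\to(\C^n,0)$, the divisor $E$ dominates the exceptional divisor of a weighted blow-up, with degree at most $2^{n4^n}$.
\end{theorem}

The bound does not depend on the discrepancy of $E$, which can be arbitrarily large. The theorem concerns the valuation: we do not claim that the rational map from $Y$ to the weighted blow-up is a morphism. Similar bounds hold for $\varepsilon$-log canonical extractions and for all log canonical places over a smooth point (Theorem~\ref{th:pairs}).

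The \emph{degree of irrationality} $\irr(V)$ is the least degree of a dominant rational map $V\dashrightarrow\PP^{\dim V}$. Theorem~\ref{th:main} gives $\irr(E)\leq2^{n4^n}$. Our second result is a converse. Put $\sigma_0=1$ and $\sigma_{r+1}=\sigma_r(\sigma_r+1)$, which gives the sequence $1,2,6,42,1806,\dots$

\begin{theorem}\label{th:examples}
Let $V$ be a variety of dimension $m\geq1$ with $\irr(V)\leq\sigma_r$. There is a divisorial contraction $Y\to\PP^{m+r+2}$ to a point whose exceptional divisor is birational to $V\times\PP^{r+1}$.
\end{theorem}

For example, $C\times\PP^2$ appears in dimension four for every hyperelliptic curve $C$. So the exceptional divisors are not birationally bounded even there. Say that $V$ \emph{occurs in dimension $n$} if some $V\times\PP^k$ is birational to the exceptional divisor of an $n$-dimensional divisorial contraction to a smooth point.

\begin{corollary}\label{cor:sharp}\leavevmode
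\begin{enumerate}
\item For $n\geq4$, the best possible bound $N(n)$ in Theorem~\ref{th:main} satisfies
\[2^{2^{n-4}}\leq N(n)\leq 2^{n4^n}.\]
\item The members $V$ of a set of varieties of given dimension all occur in bounded dimension if and only if, for some $k$, the numbers $\irr(V\times\PP^k)$ are bounded.
\end{enumerate}
\end{corollary}

In the setting of \cite{BF} we obtain a statement for orbits of any codimension, simply connected or not.

\begin{corollary}\label{cor:orbits}
Let $f\colon Y\to X$ be a divisorial contraction whose centre $Z$ has codimension $r$ and meets the smooth locus of $X$. Every irreducible component of a general fibre of $E\to Z$ satisfies the conclusion of Theorem~\ref{th:main}, with $n=r$, on a slice transversal to $Z$. If $f$ is $G$-equivariant and $Z$ is an orbit, this holds for every fibre.
\end{corollary}

To prove Theorem~\ref{th:main} we restrict $\ord_E$ to a tower of general linear projections $\A^n\to\dots\to\A^1$. At each step the valuation is described by a disc of Puiseux series, and $\varphi_j$ has to have a root in that disc. In \S\ref{s:tower} we push the log discrepancy down the tower and approximate it using two ideals of controlled order. This yields polynomials of large degree with a definite proportion of their roots near the disc. In \S\ref{s:proof} we use the restriction theorem for multiplier ideals to turn these into one polynomial of bounded degree. The examples are constructed in \S\ref{s:examples}.

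Bounded irrationality was studied for fibres of Fano fibrations by Birkar and Loginov \cite{BL}, who also found examples of unbounded genus, and by Birkar and Qu \cite{BQ}. In \cite{BQ} the general fibres form a bounded family, and the special fibres are rationally fibred over bounded varieties. By Theorem~\ref{th:examples} the latter fails in our situation. The description of valuations by discs goes back to MacLane \cite{Mac}. Jiao \cite{Jiao}, in an argument related to one of Musta\c{t}\u{a}, encodes log discrepancies along a projection of relative dimension one by two ideals, for boundaries of bounded degree on $\PP^n$. We have no such degree bound, and we construct our ideals by a version of Viehweg's fibre product trick \cite{Vie}. Proposition~\ref{pr:descent} is an explicit local estimate of the kind proved qualitatively in \cite{Bir,OAI}; we do not use those results. Weights built from Sylvester's sequence are familiar in toric geometry \cite{Nill}.

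\section{The setup}

\subsection{Convention}
The ground field is $\C$, and we use the terminology of \cite{KM}. Sections~\ref{s:mult} and~\ref{s:discs} are valid over any algebraically closed field of characteristic zero.

A \emph{valuation} on a variety $W$ means $w=\lambda\ord_F$, where $F$ is a prime divisor over $W$ and $\lambda\in\Q_{>0}$. It is \emph{integral} if $\lambda\in\Z$. Its log discrepancy is $A_W(w)=\lambda(1+a(F,W))$, also written $A(w)$. Nontrivial restrictions to subfields, and extensions to finite field extensions, are again valuations in this sense. If $W'\to W$ is a dominant generically finite morphism of smooth varieties, then
\begin{equation}\label{eq:ram}
A_W(w|_W)=A_{W'}(w)+w(\Jac_{W'/W}).
\end{equation}

\subsection{Divisorial contractions}
A \emph{divisorial contraction} is a birational morphism $f\colon Y\to X$ of normal projective varieties with the following properties: $Y$ is $\Q$-factorial and terminal, the exceptional locus is a prime divisor, $-K_Y$ is $f$-ample, and $\rho(Y/X)=1$.

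\begin{lemma}\label{le:ideal}
Let $f\colon Y\to X$ be a projective birational morphism with $X$ smooth and $Y$ normal, whose exceptional locus maps onto a point $P$. If $-K_Y$ is $f$-ample, there are an $\fm_P$-primary ideal $\fa$ and $c\in\Q_{>0}$ such that $A_X(w)-c\,w(\fa)=A_Y(w)$ for all $w$.
\end{lemma}

\begin{proof}
The divisor $K_{Y/X}$ is effective, exceptional and $f$-antiample. For $l$ sufficiently divisible, $\fa=f_*\cO_Y(-lK_{Y/X})$ generates $\cO_Y(-lK_{Y/X})$. Take $c=1/l$.
\end{proof}

\subsection{Triangular systems}
For $g\in\C[x_1,\dots,x_j]$, let $o(g)$ be the order at $0$ of $g(0,\dots,0,x_j)$. For an ideal $I$, put $o(I)=\min_{g\in I}o(g)$.

\begin{definition}
A polynomial $g\in\C[x_1,\dots,x_j]$ is \emph{distinguished} if it is monic in $x_j$ of degree $o(g)\geq1$. A \emph{triangular system} is a sequence of distinguished polynomials $\varphi_j\in\C[x_1,\dots,x_j]$, $1\leq j\leq n$. Its \emph{degree} is $\prod_j o(\varphi_j)$. A valuation $v$ is \emph{monomial} in this system if
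\[
v\Big(\sum_I a_I\varphi^I\Big)=\min_{a_I\neq0}v(\varphi^I)
\]
for all finite sums with $a_I\in\C$.
\end{definition}

A triangular system of degree $\delta$ defines a finite flat map $\A^n\to\A^n$ of degree $\delta$, and the origin is the only point over the origin. We shall prove the following statement, in which $\fm$ is the ideal of the origin.

\begin{theorem}\label{th:pairs}
Let $n\geq2$, let $\fa$ be an $\fm$-primary ideal on $\A^n$, and let $c\in\Q_{>0}$. Put $\ld(w)=A(w)-c\,w(\fa)$. Let $v$ be an integral valuation centred at the origin, and assume one of the following:
\begin{enumerate}
\item[(a)] $\ld(v)\leq1$, and $\ld(w)\geq\varepsilon$ for all integral $w$, where $0<\varepsilon\leq1$;
\item[(b)] $\ld(v)=0$, and $\ld(w)\geq0$ for all $w$.
\end{enumerate}
Then, in general linear coordinates, $v$ is monomial in a triangular system of degree at most $(2^{2n+1}/\varepsilon)^{2^{2n-3}}$ in case \textup{(a)}, and at most $(3\cdot2^n)^{2^{n-1}}$ in case \textup{(b)}.
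\end{theorem}

\section{Preliminaries on multiplier ideals}\label{s:mult}

On a smooth affine variety $W$, the multiplier ideal $\cJ(W,\fb^c)$ consists of the functions $g$ with $w(g)+A(w)>c\,w(\fb)$ for all valuations $w$ on $W$. The definition for effective $\Q$-divisors is the same. We use the following standard results from \cite[\S9.5]{Laz}.

\begin{theorem}\label{th:laz}\leavevmode
\begin{enumerate}
\item \textup{(Restriction)} If $W'\to W$ is a morphism of smooth varieties with $\fb\cO_{W'}\neq0$, then $\cJ(W',(\fb\cO_{W'})^c)\subseteq\cJ(W,\fb^c)\cO_{W'}$. Equality holds for smooth morphisms.
\item \textup{(Restriction to a divisor)} Let $H\subset W$ be a smooth prime divisor not in the support of $\Delta\geq0$, and let $0<\eta<1$ be rational. Then $\cJ(H,\Delta|_H)\subseteq\cJ(W,\Delta+(1-\eta)H)\cO_H$.
\item \textup{(Subadditivity)} $\cJ(W,\fb_1^c\fb_2^c)\subseteq\cJ(W,\fb_1^c)\,\cJ(W,\fb_2^c)$.
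\end{enumerate}
\end{theorem}

Let $T$ be a smooth variety with a smooth prime divisor $\{t=0\}$, and let $\cO$ be the local ring at the generic point of this divisor. Let $y=(y_1,\dots,y_k)$ with $k\geq0$, and let $\fb\subseteq\cO[y]$ be an ideal containing a power of $t$. Put $J=\cJ(\fb^c)\subseteq\cO[y]$ and
\[
J^\circ=\{g\in\cO[y] : w(g)+A(w)\geq w(t)+c\,w(\fb)\text{ for all $w$ on }\Spec\cO[y]\}.
\]
Since $w(t)=0$ implies $w(\fb)=0$, we have $tJ\subseteq J^\circ\subseteq J$. For an ideal $I\subseteq\cO[y]$, write $I^{\otimes N}$ for the product of its $N$ pull-backs to the $N$-th fibre power of $\Spec\cO[y]$ over $\cO$.

\begin{lemma}\label{le:powers}
We have $(J^\circ)^{\otimes N}\subseteq\cJ((\fb^{\otimes N})^c)\subseteq J^{\otimes N}$.
\end{lemma}

\begin{proof}
The second inclusion follows from Theorem~\ref{th:laz}(1) and (3). For the first, let $w$ be a valuation on the fibre power with $w(t)>0$, and let $w_i$ be its restriction to the $i$-th factor. It suffices to prove that
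\begin{equation}\label{eq:super}
A(w)-w(t)\geq\sum_{i=1}^N\big(A(w_i)-w(t)\big).
\end{equation}
Let $\Omega_w$ be the module, over the valuation ring of $w$, of $1$-forms with at most a logarithmic pole along the divisor of $w$. Define $\Omega_{w_i}$ likewise. Pull-back maps $\Omega_{w_i}$ into $\Omega_w$.

Choose coordinates $t,s_1,\dots,s_l$ at a general point of $\{t=0\}\subset T$, and put $\theta=\frac{dt}t\wedge ds_1\wedge\dots\wedge ds_l$. The form $dt/t$ has nonzero residue along the divisor of $w_i$, and $s_1,\dots,s_l$ are algebraically independent on that divisor. Hence the factors of $\theta$ are part of a basis of $\Omega_{w_i}$. Writing $dy^{(i)}$ for $dy_1\wedge\dots\wedge dy_k$ on the $i$-th factor, we get
\[
\theta\wedge dy^{(i)}=h_i\,\theta\wedge\theta_i,\qquad \theta_i\in\textstyle\bigwedge^k\Omega_{w_i},\qquad w_i(h_i)=A(w_i)-w(t).
\]
Therefore $\theta\wedge dy^{(1)}\wedge\dots\wedge dy^{(N)}$ lies in $h_1\cdots h_N\det\Omega_w$. Its order relative to $\det\Omega_w$ is $A(w)-w(t)$, and \eqref{eq:super} follows.
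\end{proof}

\section{Preliminaries on valuations and discs}\label{s:discs}

Let $u$ be an integral valuation on an affine space $S$, with function field $K$.

\subsection{Charts}
A \emph{chart} for $u$ is a dominant generically finite morphism $T\to S$, where $T$ is smooth, together with a smooth prime divisor $\{t=0\}\subset T$ such that $\ord_t$ restricts to $u$. One obtains a chart by adjoining a root of a uniformiser of $u$. By \eqref{eq:ram},
\begin{equation}\label{eq:chart}
\ord_t(\Jac_{T/S})=A(u)-1.
\end{equation}

\subsection{Expansions}\label{ss:exp}
An \emph{expansion} of $u$ is an embedding $K\subset\kappa((t))$ with $u=\ord_t$, where $\kappa$ is an algebraic closure of the residue field of $u$. Expansions exist by Cohen's structure theorem.

If $u$ is monomial with positive integer weights $e_i$, there is an expansion with $x_i=c_it^{e_i}$ and $c_i\in\kappa$. Indeed, the Laurent monomials of weight zero generate a coefficient field, and we send a Laurent monomial of least positive weight $p$ to $t^p$.

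If an integral valuation $u'$ on a larger function field $K'$ restricts to $u$, then every expansion of $u$ extends to an expansion $K'\subset\kappa'((t))$ of $u'$ with $\kappa\subseteq\kappa'$. To see this, note that $\kappa((t))$ is obtained from the completed maximal unramified extension of $K$ by taking a $p$-th root of a uniformiser, where $u(K^*)=p\Z$. Hence it embeds over $K$ in the target of any expansion of $u'$. There $t$ is a uniformiser, and $\kappa$ lies in some coefficient field.

\subsection{Discs}
Fix an expansion of $u$ and put $\K=\bigcup_q\kappa((t^{1/q}))$. The elements algebraic over $K$ are dense in $\K$. For $\alpha\in\K$ with $\ord_t\alpha\geq0$ and $r\in\Q_{\geq0}$, define
\[
\D(\alpha,r)=\{\beta\in\K:\ord_t(\beta-\alpha)\geq r\},\qquad w_{\alpha,r}(g)=\ord_t g(\alpha+\zeta t^r).
\]
Here $g\in K[z]$ and $\zeta$ is an indeterminate. The function $w_{\alpha,r}$ depends only on the disc. On polynomials it is nondecreasing in $r$.

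\begin{lemma}\label{le:discs}
The $w_{\alpha,r}$ are exactly the valuations on $S\times\A^1_z$ which restrict to $u$, and
\[A(w_{\alpha,r})=A(u)+r.\]
The integral ones are those which can be written with $\alpha\in\kappa[t]$ and $r\in\Z$.
\end{lemma}

\begin{proof}
Given a disc, we may take $\alpha$ algebraic over $K$. Choose a chart $T$ for a multiple $qu$, with $\C(T)\subset\K$, such that $\cO(T)$ contains $\alpha$ and an element $h$ of order $r$ in $\K$. The substitution $z=\alpha+h\zeta$ makes $T\times\A^1_\zeta$ a chart for $qw_{\alpha,r}$, with Jacobian $h\Jac_{T/S}$. The formula follows from \eqref{eq:chart}. If $\alpha\in\kappa[t]$ and $r\in\Z$, the valuation is clearly integral.

Conversely, let $w$ be an integral valuation restricting to $u$. Extend the expansion to $w$ and write $z=\sum_{i\geq0}a_it^i$. Some $a_i$ is not in $\kappa$, because the residue field of $w$ is transcendental over that of $u$. If $a_r$ is the first such coefficient, then $w=w_{\alpha,r}$ with $\alpha=\sum_{i<r}a_it^i$. For arbitrary $w$, apply this to an integral multiple $qw$, with $t^{1/q}$ in place of $t$.
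\end{proof}

Suppose that $u$ is centred at the origin, and let $g$ be a polynomial on $S\times\A^1_z$ with $o(g)<\infty$. By Weierstrass preparation, $g$ has exactly $o(g)$ roots $\beta_i\in\K$ of positive order, counted with multiplicity. Let $n_g(\alpha,s)$ be the number of them in $\D(\alpha,s)$. For $\ord_t\alpha>0$ we have
\begin{equation}\label{eq:roots}
w_{\alpha,r}(g)=\sum_i\min\{r,\ord_t(\beta_i-\alpha)\}=\int_0^r n_g(\alpha,s)\,ds.
\end{equation}

\section{The tower of projections}\label{s:tower}

\subsection{Construction of the tower}
Let $\fa$, $c$ and $\ld$ be as in Theorem~\ref{th:pairs}, so that $\ld\geq0$. Choose general linear coordinates $x_1,\dots,x_n$ and put $X_j=\Spec\C[x_1,\dots,x_j]$. This gives projections
\[\A^n=X_n\longrightarrow X_{n-1}\longrightarrow\dots\longrightarrow X_1.\]
For a valuation $w$ on $X_j$, set
\[
\ld_j(w)=\inf\{\ld(\widetilde w):\widetilde w\text{ is a valuation on $X_n$ restricting to }w\}.
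\]
This function is homogeneous in $w$. By Lemma~\ref{le:discs}, the least value of $A(\widetilde w)$ is $A(w)$. Hence $0\leq\ld_j(w)\leq A(w)$, with equality on the right if $w$ is not centred at the origin. Put $C=2^{n-1}$.

The generality of the coordinates is used only in the next lemma.

\begin{lemma}\label{le:general}
Every valuation $w$ on $\Lambda=\{x_1=\dots=x_{j-1}=0\}\subseteq X_n$ satisfies
\[j\,w(\fm)+A_\Lambda(w)\geq w(x_j)+c\,w(\fa).\]
\end{lemma}

\begin{proof}
Take a log resolution $\widetilde X\to X_n$ of $\fa\fm$ which is an isomorphism away from the origin. Let $Z_\fa$ and $Z$ be the divisors defined on it by $\fa$ and $\fm$. The pull-back of $\{x_i=0\}$ is $H_i+Z$. By Bertini's theorem, the $H_i$ and the exceptional divisors have simple normal crossings. So $\widetilde\Lambda=H_1\cap\dots\cap H_{j-1}$ is a smooth model of $\Lambda$, and $K_{\widetilde\Lambda/\Lambda}=(K_{\widetilde X/X_n}-(j-1)Z)|_{\widetilde\Lambda}$. Thus
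\[
(cZ_\fa+H_j+Z-jZ)|_{\widetilde\Lambda}-K_{\widetilde\Lambda/\Lambda}=(cZ_\fa-K_{\widetilde X/X_n}+H_j)|_{\widetilde\Lambda}.
\]
The right side has simple normal crossings and coefficients at most one. Its log discrepancies are therefore nonnegative, which is the assertion.
\end{proof}

\subsection{Description of the log discrepancy by two ideals}

\begin{proposition}\label{pr:two}
For all $j$ and all $m\geq1$ there are ideals $I^+,I^-$ on $X_j$ with $o(I^\pm)\leq Cm$ such that every valuation $w$ on $X_j$ satisfies
\[
\big|\,w(I^+)-w(I^-)-m\big(A(w)-\ld_j(w)\big)\big|\leq A(w).
\]
\end{proposition}

\begin{proof}
Write $S=X_j$ and $y=(x_{j+1},\dots,x_n)$.

\textbf{Step 1: the ideals.} Choose $R_0$ with $(y)^{R_0}\subseteq\fa$ and a positive integer $R\geq cR_0$. Put $V=\C[y]/(y)^R$ and $\rho=\dim V$. (For $j=n$ we have $V=\C$.) Let $1\leq p\leq\rho$ and $N=pm$. Reducing modulo $(y)^R$ and taking exterior products in $m$ groups of $p$ factors gives an $\cO(S)$-linear map
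\[
\omega_p\colon\cO(S)\otimes\C[y]^{\otimes N}\longrightarrow\cO(S)\otimes\big(\textstyle\bigwedge^pV\big)^{\otimes m}.
\]
The source is the coordinate ring of the $N$-th fibre power of $X_n$ over $S$. Let $J_N$ be the multiplier ideal of $(\fa^{\otimes N})^c$ in this ring. Let $I_p\subseteq\cO(S)$ be generated by the coordinates of the elements of $\omega_p(J_N)$, and put $I_0=\cO(S)$. We take $I^+=I_\rho$ and $I^-=I_{\rho-1}$.

\textbf{Step 2: an upper bound.} Let $T$, $t$ and $\cO$ be as in \S\ref{s:mult}, and let $T\to S$ be a nonconstant morphism. Then $\fb=\fa\cO[y]$ contains a power of $t$, so $J^\circ$ and $J$ are defined. Both contain $(y)^R$, because $A(w)\geq w(t)$ for all $w$.

Their images in $\cO\otimes V$ are submodules of full rank. Let $\ell_p^\circ$ and $\ell_p$ be the orders of the ideals of $p\times p$ minors of these submodules. Each is the sum of the exponents of the $p$ smallest elementary divisors. Since $tJ\subseteq J^\circ$, we have $\ell_p^\circ\leq\ell_p+p$.

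By Lemma~\ref{le:powers} and Theorem~\ref{th:laz}(1), the $\cO$-span of $J_N$ contains $(J^\circ)^{\otimes N}$. Applying $\omega_p$ gives
\begin{equation}\label{eq:upper}
\ord_t(I_p\cO)\leq m\ell_p^\circ.
\end{equation}
Take for $T$ the $x_j$-axis of $S$, with $t=x_j$. Lemma~\ref{le:general} says that $(t,y)^j\subseteq J^\circ$. Hence
\[
\ell_p^\circ\leq\ell_\rho^\circ=\operatorname{length}(\cO[y]/J^\circ)\leq\binom n{j-1}\leq C,
\]
and \eqref{eq:upper} yields $o(I_p)\leq Cm$.

\textbf{Step 3: a lower bound.} Now let $w$ be integral and let $T$ be a chart for $w$. By \eqref{eq:ram}, \eqref{eq:chart} and Lemma~\ref{le:powers},
\[t^{A(w)-1}J_N\subseteq\cJ((\fb^{\otimes N})^c)\subseteq J^{\otimes N}.\]
Applying $\omega_p$ and combining with \eqref{eq:upper}, we find
\begin{equation}\label{eq:both}
m\ell_p-A(w)\leq w(I_p)\leq m\ell_p+m\rho.
\end{equation}
This also holds for $p=0$, with $\ell_0=0$.

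\textbf{Step 4: the largest elementary divisor.} The number $\ell_\rho-\ell_{\rho-1}$ is the least $\lambda\geq0$ such that $t^\lambda$ annihilates $\cO[y]/J$, that is, such that $t^\lambda\in J$.

The valuations on $\Spec\cO[y]$ with value $1$ on $t$ restrict to the valuations $\widetilde w$ on $X_n$ lying over $w$. All such $\widetilde w$ arise, because the extensions of $w$ to a Galois closure of $\C(T)/\C(S)$ are conjugate. By \eqref{eq:ram} and \eqref{eq:chart}, the condition $t^\lambda\in J$ therefore reads
\[\lambda+1+\ld(\widetilde w)-A(w)>0\quad\text{for all $\widetilde w$ over $w$}.\]
So $\ell_\rho-\ell_{\rho-1}$ differs from $A(w)-\ld_j(w)$ by at most one. With \eqref{eq:both} this gives
\[
\big|\,w(I^+)-w(I^-)-m\big(A(w)-\ld_j(w)\big)\big|\leq A(w)+m(\rho+1).
\]
For an arbitrary valuation $w$, apply this to its integral multiples $qw$, divide by $q$, and let $q\to\infty$.
\end{proof}

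\subsection{A lower bound along the tower}

\begin{proposition}\label{pr:descent}
Let $j\geq2$ and $0<\tau\leq1$. If $\ld_j\geq\tau$ on all integral valuations on $X_j$, then $\ld_{j-1}\geq\tau^2/2^{2n+1}$ on all integral valuations on $X_{j-1}$.
\end{proposition}

\begin{proof}
Let $u$ be an integral valuation on $X_{j-1}$. We must bound $\ld_j(w)$ from below for every $w=w_{\alpha,r}$ over $u$. If $w$ is not centred at the origin, then $\ld_j(w)=A(u)+r\geq1$. So assume that it is, and take $\alpha$ to be a finite sum of terms of positive order.

Fix $m$, and let $g^\pm$ be very general linear combinations of generators of the ideals $I^\pm$ of Proposition~\ref{pr:two}. Then $o(g^\pm)\leq Cm$. Also $w_{\alpha',s}(g^\pm)=w_{\alpha',s}(I^\pm)$ for all truncations $\alpha'$ of $\alpha$ and all $s\in\Q_{\geq0}$. Put
\[
h(\alpha',s)=A(u)+s-\tfrac1m\big(w_{\alpha',s}(g^+)-w_{\alpha',s}(g^-)\big).
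\]
For $s\leq r+1$, this differs from $\ld_j(w_{\alpha',s})$ by at most $\eta_m=(A(u)+r+1)/m$. By \eqref{eq:roots} its slope in $s$ is $1-(n_{g^+}-n_{g^-})/m$, which has absolute value at most $C+1$.

Let $r_0$ be the largest $s\in(0,r]$ with $n_{g^+}(\alpha,s)\geq m$, or $0$ if there is none. It is rational. The slope is positive between $r_0$ and $r$, so $h(\alpha,r_0)\leq h(\alpha,r)$.

Let $\alpha_0$ consist of the terms of $\alpha$ of exponent less than $r_0$, and let $p$ be the least common denominator of these exponents. We claim that $p\leq C$. This is clear if $r_0=0$. Otherwise, the $p$ conjugates of $\alpha_0$ over $\kappa((t))$ are the centres of $p$ disjoint conjugates of the disc $\D(\alpha_0,r_0)=\D(\alpha,r_0)$. Each contains at least $m$ roots of $g^+$ of positive order, so $pm\leq Cm$.

Put $Q=2(C+1)/\tau$. By Dirichlet's approximation theorem there are integers $1\leq q\leq Q$ and $a\geq0$ with $|pqr_0-a|<1/Q$. Put $s=a/(pq)$. The valuation $pq\,w_{\alpha_0,s}$ is integral, so
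\[
\tau\leq pq\ld_j(w_{\alpha_0,s})\leq pq\big(h(\alpha,r_0)+\eta_m\big)+\frac{C+1}Q\leq CQ\big(\ld_j(w)+2\eta_m\big)+\frac\tau2.
\]
Letting $m\to\infty$, we obtain $\ld_j(w)\geq\tau^2/(4C(C+1))\geq\tau^2/2^{2n+1}$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

We construct the polynomials $\varphi_j$ one at a time. The inductive step rests on two lemmas, the first of which is about a plane.

\begin{lemma}\label{le:plane}
Let $\kappa$ be algebraically closed of characteristic zero. Let $\Delta$ be an effective $\Q$-divisor on $\Spec\kappa[t,z]$ whose branches at the origin are $\{z=\beta_i\}$, with distinct $\beta_i\in t\kappa[[t]]$ and coefficients $\mu_i>0$. Let $\alpha\in t\kappa[t]$, let $s$ be a positive integer, and put $b=w_{\alpha,s}$. Suppose that $M=\sum_{\beta_i\in\D(\alpha,s)}\mu_i$ is a positive integer. Then for every rational $0<\eta<1$,
\[b\big(\cJ((1-\eta)\Delta)\big)<b(\Delta)-s+1.\]
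\end{lemma}

\begin{proof}
Any two discs are nested or disjoint. So we can number the $\beta_i$ in such a way that those in any given disc are consecutive, and those in $\D(\alpha,s)$ come first. Let $N_i$ be the number of integers other than $M$ in the interval
\[(\mu_1+\dots+\mu_{i-1},\ \mu_1+\dots+\mu_i].\]
For a disc $\D$, let $N(\D)$ and $\mu(\D)$ be the sums of the $N_i$ and of the $\mu_i$ over $\beta_i\in\D$.

If $\D\supseteq\D(\alpha,s)$, then $N(\D)=\lfloor\mu(\D)\rfloor-1\leq\mu(\D)-1$. Any other disc corresponds to a possibly empty interval of length $\mu(\D)$ whose interior avoids $M$, so $N(\D)\geq\mu(\D)-1$. For the same reason $N_i\geq\mu_i-1$. It follows that the function
\[
\Phi(\alpha',s')=\int_0^{s'}\big(N(\D(\alpha',x))+1-\mu(\D(\alpha',x))\big)\,dx
\]
attains its minimum at $(\alpha,s)$, and that this minimum is at most zero.

Put $a=\lceil-\Phi(\alpha,s)\rceil$ and $g=t^a\prod_i(z-\beta_i)^{N_i}$. This is a function on an \'etale neighbourhood of the origin. By Lemma~\ref{le:discs}, a valuation $w$ centred at the origin with $w(t)=1$ is some $w_{\alpha',s'}$, and then
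\[w(g)+A(w)-w(\Delta)=a+1+\Phi(\alpha',s')>0.\]
Along the branches of $\Delta$ we have $N_i+1>(1-\eta)\mu_i$. So $g$ lies in the multiplier ideal at the origin. Finally,
\[b(g)=a+\Phi(\alpha,s)-s+b(\Delta)<b(\Delta)-s+1.\]
The lemma follows because multiplier ideals commute with \'etale pull-back.
\end{proof}

\begin{lemma}\label{le:key}
Let $u$ be the monomial valuation on $\A^{j-1}$ with positive integer weights $e_i$, with the expansion $x_i=c_it^{e_i}$. Let $\alpha\in t\kappa[t]$, let $r\geq2$ be an integer, and put $v=w_{\alpha,r}$ and $b=w_{\alpha,r-1}$. Suppose that $g\in\C[x,z]$ satisfies $o(g)<\infty$ and $v(g)>b(g)$. Then some distinguished polynomial of degree at most
\[\frac{3\,o(g)}{v(g)-b(g)}\]
in $z$ has a root in $\D(\alpha,r)$.
\end{lemma}

\begin{proof}
Put $\nu=v(g)-b(g)$ and $n'=n_g(\alpha,r-1)$. By \eqref{eq:roots}, $n'\geq\nu$. Let $M=\lceil2n'/\nu\rceil$ and $\Delta=\frac M{n'}\operatorname{div}(g)$. Then $2/\nu\leq M/n'\leq3/\nu$, so
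\begin{equation}\label{eq:gap}
v(\Delta)\geq b(\Delta)+2.
\end{equation}
Moreover, the restriction of $\Delta$ to the $z$-axis has multiplicity at most $d=3o(g)/\nu$ at the origin.

Choose $q\geq3$ such that the roots of $g$ of positive order are power series in $t'=t^{1/q}$. Put $e=\sum e_i$ and $\theta=b(\Delta)-(r-1)+1/q$. Fix a rational $0<\eta<1$ with $\eta q(v(\Delta)+e)\leq1$.

\textbf{Step 1.} \emph{There is $h\in\C[x,z]$ with $b(h)<v(h)$ and $b(h)<\theta$.}

In $W=\Spec\kappa[x,z,t']$ consider the divisors $H_i=\{x_i=c_i(t')^{qe_i}\}$. They meet transversally in a plane $L$ with coordinates $(t',z)$. Let $b_L$ be the valuation on $L$ with weights $(1,q(r-1))$ in $(t',z-\alpha)$. It induces $qb$ on $\C[x,z]$.

Apply Lemma~\ref{le:plane} to $\Delta|_L$, and then Theorem~\ref{th:laz}(2) once for each $H_i$. We obtain
\[
\Gamma\in\cJ\Big(W,(1-\eta)\big(\Delta+\textstyle\sum H_i\big)\Big)\quad\text{with}\quad b_L(\Gamma|_L)<q\theta.
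\]
Write $\Gamma=\sum\lambda_a(t')^i\,\Gamma_{a,i}$, where $(\lambda_a)$ is a basis of $\kappa$ over $\C$ and $\Gamma_{a,i}\in\C[x,z]$. Some $h=\Gamma_{a,i}$ satisfies
\begin{equation}\label{eq:small}
qb(h)+i<q\theta.
\end{equation}
In particular $b(h)<\theta$.

The formula $\widetilde v(\Gamma)=\min_{a,i}(qv(\Gamma_{a,i})+i)$ defines a valuation on $W$. It is obtained from $qv$ by extending the ground field to $\kappa$ and giving $t'$ weight one. Thus $A(\widetilde v)=q(e+r)+1$ and $\widetilde v(\Delta+\sum H_i)=q(v(\Delta)+e)$. Since $\Gamma$ is in the multiplier ideal,
\[
qv(h)+i\geq\widetilde v(\Gamma)>qv(\Delta)-qr-2\geq q\theta.
\]
The last inequality uses \eqref{eq:gap} and $q\geq3$. Comparing with \eqref{eq:small} gives $v(h)>b(h)$.

\textbf{Step 2.} \emph{There is a distinguished polynomial $h_1$ of degree at most $d$ in $z$ with $b(h_1)<v(h_1)$.}

Using Theorem~\ref{th:laz}(2) to lift from the $z$-axis, we find
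\[
h_0\in\cJ\Big(\A^j,(1-\eta)\big(\Delta+\textstyle\sum\{x_i=0\}\big)\Big)\quad\text{with}\quad o(h_0)\leq d.
\]
As $A(v)=e+r$, we have $v(h_0)>v(\Delta)-r-1/q\geq\theta>b(h)$. A general linear combination $h_1$ of $h$ and $h_0$ therefore satisfies $o(h_1)\leq d$ and $b(h_1)\leq b(h)<v(h_1)$.

Replace $h_1$ by its Weierstrass polynomial, and truncate the coefficients at a high order. This changes neither value, since $b$ and $v$ are centred at the origin.

\textbf{Step 3.} Write $h_1(\alpha+\zeta t^{r-1})=t^{b(h_1)}\Pi(\zeta)$, where $\Pi\in\kappa[[t]][\zeta]$ has nonzero reduction $\overline\Pi\in\kappa[\zeta]$. The inequality $v(h_1)>b(h_1)$ says that $\overline\Pi$ vanishes at $0$, say to order $l\geq1$. Then the $(l-1)$-th derivative of $\overline\Pi$ has a simple zero at $0$. By Hensel's lemma, the $(l-1)$-th derivative of $\Pi$ has a root in $t\kappa[[t]]$. Hence $\partial^{l-1}h_1/\partial z^{l-1}$ has a root in $\D(\alpha,r)$. Up to a nonzero constant, this polynomial is distinguished.
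\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pairs}]
Put $B=2^{2n+1}$. Set $\tau=B(\varepsilon/B)^{2^{n-2}}$ in case (a), and $\tau=1$ in case (b). Let $v_j$ be the restriction of $v$ to $X_j$. For $j\geq2$, every integral valuation $b$ on $X_j$ satisfies
\begin{equation}\label{eq:tau}
1+\ld_j(b)-\ld_j(v_j)\geq\tau.
\end{equation}
Indeed, $\ld_j(v_j)\leq\ld(v)$ by definition. In case (b) it remains to recall that $\ld_j(b)\geq0$. In case (a), repeated use of Proposition~\ref{pr:descent} gives $\ld_j(b)\geq\tau$.

Take $\varphi_1=x_1$. Suppose that $v_{j-1}$ is monomial in a triangular system $\varphi_1,\dots,\varphi_{j-1}$ of degree $\delta_{j-1}$. Let $\pi\colon X_{j-1}\to\A^{j-1}$ be the corresponding finite map, and let $u$ be the monomial valuation induced on its target. By \S\ref{ss:exp}, $v_{j-1}$ has an expansion in which $\varphi_i=c_it^{e_i}$.

By Lemma~\ref{le:discs}, $v_j=w_{\alpha,r}$ with $\alpha\in t\kappa[t]$ and an integer $r\geq1$. We claim that there is a distinguished $\varphi_j$ with a root in $\D(\alpha,r)$ and
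\begin{equation}\label{eq:degree}
o(\varphi_j)\leq6C\delta_{j-1}/\tau.
\end{equation}

If $r=1$, take $\varphi_j=x_j$. Otherwise put $b=w_{\alpha,r-1}$. This valuation is integral, $A(b)=A(v_j)-1$, and $b\leq v_j$ on polynomials. In particular $b(I^-)\leq v_j(I^-)$ for the ideal $I^-$ of Proposition~\ref{pr:two}. That proposition and \eqref{eq:tau} give
\[v_j(I^+)-b(I^+)\geq m\tau-2A(v_j).\]
So for large $m$, a general $g\in I^+$ satisfies $v_j(g)-b(g)\geq m\tau/2$ and $o(g)\leq Cm$.

Let $g'$ be the norm of $g$ under $\pi\times\mathrm{id}\colon X_j\to\A^{j-1}\times\A^1$. Since $\pi^{-1}(0)$ is supported at the origin, $o(g')=\delta_{j-1}o(g)$. Since $g$ divides the pull-back of $g'$, we have $v_j(g')-b(g')\geq m\tau/2$. Apply Lemma~\ref{le:key} to $u$ and $g'$, and pull the resulting polynomial back to $X_j$. This proves the claim.

Because $\varphi_j$ has a root in $\D(\alpha,r)$, the lowest $t$-coefficient of $\varphi_j(\alpha+\zeta t^r)$ is a nonconstant polynomial in $\zeta$. Its powers are linearly independent over $\kappa$. Hence
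\[v_j\Big(\sum_i h_i\varphi_j^i\Big)=\min_i v_j(h_i\varphi_j^i)\quad\text{for all }h_i\in\cO(X_{j-1}),\]
and $v_j$ is monomial in $\varphi_1,\dots,\varphi_j$.

By \eqref{eq:degree}, $\delta_j\leq(6C/\tau)\delta_{j-1}^2$. As $\delta_1=1$, we get $\delta_n\leq(6C/\tau)^{2^{n-1}}$. In case (b) we have $6C/\tau=3\cdot2^n$. In case (a) we have $6C/\tau\leq(B/\varepsilon)^{2^{n-2}}$, since $6C\leq B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Lemma~\ref{le:ideal} near $P$. An \'etale map $(X,P)\to(\A^n,0)$ identifies the ideals primary to these two points. It also identifies the divisors centred at them, preserving log discrepancies and function fields. Since $Y$ is terminal and $A_Y(\ord_E)=1$, we are in case (a) of Theorem~\ref{th:pairs} with $\varepsilon=1$. The degree of the triangular system is at most $2^{(2n+1)2^{2n-3}}\leq2^{n4^n}$.

The restriction of $\ord_E$ to $\C(\varphi_1,\dots,\varphi_n)$ is a multiple of the valuation of a weighted blow-up, whose exceptional divisor is rational. The degree of the extension of residue fields is at most $d_1\cdots d_n$.
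\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
As in \cite{BF}, cut $X$ by $\dim Z$ general hyperplanes, obtaining a variety $H$. It is smooth and transversal to $Z$ at each $P\in H\cap Z$, and these points fill a dense open subset of $Z$ as $H$ varies. By Bertini's theorem and adjunction, $f^{-1}(H)$ is terminal and its anticanonical divisor is ample over $H$. The components of the fibre of $E$ over $P$ are prime divisors on $f^{-1}(H)$. The preceding proof used nothing more, so it applies to each of them. If $Z$ is an orbit, translate by $G$.
\end{proof}

\section{Examples}\label{s:examples}

Let $V$ be as in Theorem~\ref{th:examples}, and put $g=\irr(V)\leq\sigma_r$. Choose a primitive element of a degree $g$ extension $\C(V)/\C(\PP^m)$ and clear denominators. This shows that, for some $k\geq1$, the variety $V$ is birational to an irreducible hypersurface
\[
F(x,y)=y^g+F_1(x)y^{g-1}+\dots+F_g(x)=0
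\]
of degree $d=gk$ in $\PP(1^{m+1},k)$. Here $x=(x_0,\dots,x_m)$.

For $1\leq l\leq r$, put $b_l=\sigma_r/(\sigma_{l-1}+1)$. These are integers dividing $\sigma_r$. The identity $1/(\sigma_{l-1}+1)=1/\sigma_{l-1}-1/\sigma_l$ gives $1+\sum b_l=\sigma_r$. We write $\{\cdot\}$ for the fractional part.

\begin{lemma}\label{le:sylvester}
For $0<\nu\leq1$ we have $\nu+\sum_l\{b_l\nu\}\geq\min(1,\sigma_r\nu)$.
\end{lemma}

\begin{proof}
The left side is congruent to $\sigma_r\nu$ modulo $\Z$, and equals $\sigma_r\nu$ before its first discontinuity. It is right continuous and increases between discontinuities. At a discontinuity some $b_l\nu$ is an integer. Then so is $\sigma_r\nu$, and the left side is a positive integer.
\end{proof}

Put $n=m+r+2$, and consider the graded domain
\[
R=\C[u,x_0,\dots,x_m,y,z_1,\dots,z_r,s]/(us-F(x,y)),
\]
where $u,x_i,y,z_l,s$ have weights $-1,\,1,\,k,\,kb_l,\,d+1$ respectively. Since $u^{d+1}s=F(ux,u^ky)$, the ring $R_0$ is a polynomial ring in the $n$ variables $ux_i$, $u^ky$, $u^{kb_l}z_l$. Define
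\[
f\colon Y=\Proj\bigoplus_{i\geq0}R_i\longrightarrow\Spec R_0=\A^n.
\]
This morphism is projective and is an isomorphism away from the origin. The fibre over the origin is supported on the prime divisor
\[
E=\{u=0\}=\{F=0\}\subset\PP(1^{m+1},k,kb_1,\dots,kb_r,d+1).
\]
The chart $x_0=1$ shows that $E$ is birational to $V\times\PP^{r+1}$.

\begin{proposition}\label{pr:terminal}
The variety $Y$ is terminal.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first show that $\Spec R$ is terminal. Its singular locus lies in $\{u=s=0\}$, over the singular locus of the reduced hypersurface $\{F=0\}\subset\A^n_{x,y,z}$. So $\Spec R$ is a normal hypersurface. Its canonical sheaf is generated by $\frac{du}u\wedge dx\wedge dy\wedge dz$.

Let $w$ be an integral valuation centred in the singular locus. The image of its centre in $\A^n_{x,y,z}$ has codimension at least two. Choose local coordinates $\xi_1,\dots,\xi_n$ at a general point of this image, with $\xi_1$ and $\xi_2$ vanishing on it. A wedge product of logarithmic differentials has at most a simple pole along any divisor. Hence $A(w)\geq\sum w(\xi_i)\geq2$.

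\textbf{Step 2.} The variety $Y$ is covered by the quotients $U_\xi/\boldsymbol\mu_a$, where $\xi$ is a variable of weight $a>0$ and $U_\xi=\{\xi=1\}\subset\Spec R$. The action map $\C^*\times U_\xi\to\Spec R$ is \'etale, so $U_\xi$ is terminal. The group $\boldsymbol\mu_a$ acts freely outside $\{u=x_0=\dots=x_m=0\}$, hence freely in codimension one. In particular $Y$ is normal and $\Q$-Gorenstein.

Let $D$ be an exceptional prime divisor over $Y$. Extend $\ord_D$ to a valuation $w$ on some $U_\xi$. Then $A_Y(\ord_D)=A_{U_\xi}(w)$, and we must show that this exceeds one. Put $\mu=\{-w(u)\}$. If $\xi'$ is a variable of weight $a'$, then $u^{a'}\xi'$ is invariant, so
\begin{equation}\label{eq:cong}
w(\xi')\equiv a'\mu\pmod\Z.
\end{equation}
We have $\C(U_\xi)=\C(Y)(u)$ with $u^a\in\C(Y)$. If $\mu=0$, this extension is unramified at $D$. Then $w$ is integral, and we are done because $U_\xi$ is terminal.

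\textbf{Step 3.} Suppose that $\mu>0$. Then $u$ and all the $x_i$ vanish at the centre of $w$. So does $y$, because $F$ is monic in $y$. Thus $\xi$ is $s$ or one of the $z_l$. Let $\nu\in(0,1]$ be congruent to $k\mu$ modulo $\Z$. By \eqref{eq:cong},
\[w(x_i)\geq\mu,\qquad w(y)\geq\nu,\qquad w(z_l)\geq\{b_l\nu\}.\]
The variety $U_s$ is an affine space with coordinates $x,y,z$. On $U_{z_l}$, the canonical sheaf is generated by the form of Step 1 with $dz_l$ omitted. In both cases, using $m\geq1$ and Lemma~\ref{le:sylvester},
\[
A(w)\geq\sum_iw(x_i)+w(y)+\sum_lw(z_l)\geq2\mu+\min(1,\sigma_r\nu).
\]
Now apply \eqref{eq:cong} to $\xi$, which has value zero. If $\xi=z_l$, then $b_l\nu$ is a positive integer, so $\sigma_r\nu\geq1$. If $\xi=s$, then $\mu+g\nu\equiv(d+1)\mu$ is a positive integer, so $\sigma_r\nu\geq g\nu\geq1-\mu$. In either case $A(w)\geq1+\mu>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:examples}]
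Extend $f$ by the identity to a morphism onto $\PP^n$. Since $u$ has weight $-1$, the divisor $-E$ is $\Q$-Cartier and $f$-ample. Every Weil divisor on $Y$ is the sum of a pull-back and a multiple of $E$. So $Y$ is $\Q$-factorial and $\rho(Y/\PP^n)=1$. The discrepancy of $E$ is positive because $\PP^n$ is smooth, so $-K_Y$ is $f$-ample. By Proposition~\ref{pr:terminal}, $f$ is a divisorial contraction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
(1) Take a curve $V$ of gonality $\sigma_{n-3}\geq2^{2^{n-4}}$. By Theorem~\ref{th:examples} it occurs in dimension $n$, so there is a dominant map $V\times\PP^{n-2}\dashrightarrow\PP^{n-1}$ of degree at most $N(n)$. The preimage of a general line is an irreducible curve of gonality at most $N(n)$. Such curves join general pairs of points, so they dominate $V$. Gonality does not decrease when passing to a cover, hence $N(n)\geq\sigma_{n-3}$. The upper bound is Theorem~\ref{th:main}.

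(2) If $V$ occurs in dimension at most $n$, then $\irr(V\times\PP^n)\leq2^{n4^n}$ by Theorem~\ref{th:main}. For the converse, apply Theorem~\ref{th:examples} to $V\times\PP^{k+1}$.
\end{proof}

\end{document}
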